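\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\title[A $4\times4$ Counterexample to Rational Dilation]{A $4\times4$
Counterexample to Rational Dilation on Domains with Two or More Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof that every compact planar domain with analytic
boundary and at least two holes is a spectral set, but not a complete
spectral set, for some $4\times4$ matrix. This contains Pickering's theorem
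on symmetric domains, and requires no symmetry.
\end{abstract}

\maketitle

\subsection{Definitions}

Throughout, $R\subseteq\CC$ is a bounded connected open set whose boundary
$B$ is the union of disjoint analytic Jordan curves $B_0,\ldots,B_n$. We put
$X=R\cup B$ and say that $X$ has $n$ \emph{holes}. We orient $B$ positively
with respect to $R$, and write $ds$ for arc length. In \cite{Pickering},
such a domain is called \emph{symmetric} when it also carries an
anticonformal involution fixing $2n+2$ points of $B$.

We write $\HH(X)$ for the algebra of functions analytic near $X$, and
$\mathcal{R}(X)$ for the rational functions in it. Scalar and matrix valued
functions are given the supremum norm $\|\cdot\|_\infty$ over $X$. A
homomorphism $\pi$ from one of these algebras to $\mathcal{B}(\mathcal{H})$
is applied to matrices entry by entry. It is \emph{$m$-contractive} if
$\|\pi(F)\|\le\|F\|_\infty$ for all $m\times m$ matrices $F$ over the
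algebra. It is \emph{contractive} if this holds for $m=1$, and
\emph{completely contractive} if it holds for every $m$.

\subsection{Introduction}

If $T\in\mathcal{B}(\mathcal{H})$ has spectrum in $X$, then
$\pi(p/q)=p(T)q(T)^{-1}$ defines a homomorphism on $\mathcal{R}(X)$. One
calls $X$ a (\emph{complete}) \emph{spectral set} for $T$ when $\pi$ is
(completely) contractive. We are concerned with the \emph{rational dilation
conjecture} for $X$.

\begin{conjecture}
Whenever $X$ is a spectral set for $T$, there is a normal operator $N$ on a
Hilbert space containing $\mathcal{H}$, with spectrum in $B$, such that
$f(T)=P_{\mathcal{H}}f(N)|_{\mathcal{H}}$ for all $f\in\mathcal{R}(X)$.
\end{conjecture}

By a theorem of Arveson, such an $N$ exists exactly when $\pi$ is completely
contractive (see \cite[Cor.~7.8]{Paulsen}). The conjecture is true when
$n=0$, by work of Sz.-Nagy, Berger, Foias and Lebow (see \cite{Paulsen}),
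and when $n=1$, by work of Agler \cite{Agler}. Agler, Harland and Raphael
\cite{AHR} used machine computation to find a $4\times4$ counterexample on
one domain with two holes. Dritschel and McCullough \cite{DM} disproved the
conjecture on all domains with two holes; their operator can be taken to be
a matrix, but with no bound on its size. Pickering \cite{Pickering} extended
their method to symmetric domains with $2\le n<\infty$ holes. The last two
proofs go through extreme positive harmonic functions, theta functions, a
cone separation argument and transfer function realisations.

We prove the following without any of those tools. Its symmetric case gives
the main theorem of \cite{Pickering}. As far as we know, the non-symmetric
case with $n\ge3$ is new, as is the uniform bound on the size of $T$.

\begin{thm}\label{thm:main}
Suppose $X$ has $2\le n<\infty$ holes. There is a $4\times4$ matrix $T$,
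whose spectrum is a single point of $R$, for which the homomorphism
$\pi(p/q)=p(T)q(T)^{-1}$ on $\mathcal{R}(X)$ is contractive but not
$2$-contractive. In particular, $\pi$ is not completely contractive.
\end{thm}

\begin{proof}[Proof Outline]
Let $\psi$ be the Ahlfors function at a suitable $b\in R$, and expand
functions vanishing at $b$ as $f=c_1\psi+c_2\psi^2+\cdots$. We write down a
matrix $T$ for which contractivity amounts to an upper bound on
$|c_1|^2+2\epsilon|c_2|$ over the unit ball. For small $\epsilon$, this
quantity is largest near $\psi$, where $c_2$ is governed by one complex
valued function $\xi$ on $B$. To first order, a scalar perturbation
multiplies $\psi$ by $1$ plus an imaginary function, and so can use only one
real component of $\xi$. A matrix perturbation can use the whole of $\xi$,
through the skew-adjoint matrix
$\left(\begin{smallmatrix}0&\xi\\-\bar\xi&0\end{smallmatrix}\right)$. With
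two holes we can choose $b$ so that the values of $\xi$ do not lie on a line
through the origin, and then matrices beat the scalar bound.
\end{proof}

\section{Kernel Functions}

\subsection{The Ahlfors Function}

Apart from elementary complex analysis, the only function theory we need is
the following classical description of the Szeg\H{o} and Garabedian kernels,
valid for any number of holes. It goes back to \cite{Garabedian}. See
\cite[Chs.~7 and 13]{Bell} for a textbook account; the joint continuation
across an analytic boundary is also recorded in \cite{BellComplexity}.

\begin{thm}\label{thm:kernels}
There are functions $S(z,a)$ and $L(z,a)$ such that:
\begin{enumerate}
\item on a neighbourhood of $X\times R$, the function $S(z,a)$ is analytic
in $(z,\bar a)$, and $L(z,a)-\frac{1}{2\pi(z-a)}$ is analytic in $(z,a)$;
\item\label{itm:boundary}
$\overline{S(z,a)}\,ds=-iL(z,a)\,dz$ for $z\in B$ and $a\in R$;
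\item $S(a,a)>0$, and $L(z,a)\neq0$, for $a\in R$ and
$z\in X\setminus\{a\}$.
\end{enumerate}
\end{thm}

Let $h_j$ be the harmonic function on $R$ with boundary values $1$ on $B_j$
and $0$ on the rest of $B$. It continues harmonically across $B$ by
reflection, so $\partial h_j:=\partial h_j/\partial z$ belongs to $\HH(X)$.
The hypothesis $n\ge2$ enters only through the next lemma.

\begin{lem}\label{lem:b}
There is a point $b\in R$ at which the complex numbers $\partial h_1(b)$ and
$\partial h_2(b)$ are linearly independent over $\mathbb{R}$.
\end{lem}

\begin{proof}
As $h_2$ is not constant, $\partial h_1/\partial h_2$ is meromorphic on $R$.
If there were no such $b$, this function would be real wherever
$\partial h_2\ne0$, and so would be a real constant $t$. Then $h_1-th_2$
would be constant, whereas it equals $0$ on $B_0$ and $1$ on $B_1$.
\end{proof}

We fix this $b$, abbreviate $S=S(\cdot,b)$ and $L=L(\cdot,b)$, and set
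\[
\psi=\frac{S}{L}\,,\qquad
d\nu=\frac{|S|^2\,ds}{S(b)}=\frac{SL\,dz}{iS(b)}\,,\qquad
\MM=\left\{\frac{g}{S}:\,g\in\HH(X)\right\}.
\]
The function $1/L$ lies in $\HH(X)$, and its only zero in $X$ is a simple
zero at $b$. Also $|S|=|L|>0$ on $B$. Hence the \emph{Ahlfors function}
$\psi$ lies in $\HH(X)$, is unimodular on $B$, and satisfies $\psi(b)=0$ and
$\psi'(b)=2\pi S(b)>0$. Moreover
\[
\psi\MM=\HH_b:=\{f\in\HH(X):\,f(b)=0\}\,.
\]
The space $\MM$ is an $\HH(X)$-module containing $\HH(X)$, and its members
are analytic at $b$ and along $B$. By the residue theorem,
\begin{equation}\label{eq:mean}
\int_B u\,d\nu=\frac{1}{iS(b)}\int_B(uS)L\,dz=u(b)\,,\qquad u\in\MM\,.
\end{equation}
In particular, $\nu$ is a probability measure. Its support is all of $B$.

\subsection{Varying the Base Point}

The remaining functions we need come from differentiating the kernels in
$a$, a device familiar from work on the curvature of analytic capacity (see
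\cite{Burbea}).

\begin{lem}\label{lem:zeta}
There are a function $\zeta\in\MM$ with $\zeta(b)=0$, and a function
$\zeta^\sharp$ meromorphic near $X$, such that $\zeta^\sharp=\bar\zeta$ on
$B$, the only pole of $\zeta^\sharp$ in $X$ is at $b$, and
$\zeta^\sharp-1/\psi$ is analytic at $b$.
\end{lem}

\begin{proof}
Put
\[
u=\frac1S\,\frac{\partial S}{\partial\bar a}(\cdot,b)\in\MM\,,\qquad
w=\frac1L\,\frac{\partial L}{\partial a}(\cdot,b)\,.
\]
Applying $\partial/\partial a$ to the identity in
Theorem~\ref{thm:kernels}(\ref{itm:boundary}), and dividing by that
identity, gives $\bar u=w$ on $B$. The only pole of $w$ in $X$ is a simple
pole at $b$, with residue $1$. Since $\psi'(b)$ is real, we may take
$\zeta=(u-u(b))/\psi'(b)$ and $\zeta^\sharp=(w-\overline{u(b)})/\psi'(b)$.
\end{proof}

We now define
\[
\xi=\zeta-\psi\,,\qquad
\xi^\sharp=\zeta^\sharp-\frac1\psi\,,\qquad
\eta=\frac{1+\zeta\zeta^\sharp}{2}-\psi\zeta^\sharp\,.
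\]
All three belong to $\MM$. Indeed, the poles at $b$ cancel in
$S\xi^\sharp=S\zeta^\sharp-L$, and in $S\eta$ the pole of $\zeta^\sharp$ is
cancelled by the zeroes of $S\zeta$ and $\psi$ at $b$. Since $|\psi|=1$ on
$B$, we have
\begin{equation}\label{eq:onB}
\xi^\sharp=\bar\xi\quad\text{and}\quad
2\Re\eta=|\zeta-\psi|^2=|\xi|^2\qquad\text{on }B\,.
\end{equation}

\begin{defn}
Let $K=\|\xi\|_{L^2(\nu)}$ and
$k=\max_{|\lambda|=1}\|\Re(\lambda\xi)\|_{L^2(\nu)}$.
\end{defn}

\begin{lem}\label{lem:gap}
We have $k<K$.
\end{lem}

\begin{proof}
Otherwise $\Im(\lambda\xi)$ has norm zero for some unimodular $\lambda$, so
$\lambda\xi$ is real on $B$. Along $B$ we have
$0=dh_j=2\Re(\partial h_j\,dz)$, so $d\mu_j=\partial h_j\,dz/(2\pi i)$ is a
real measure on $B$. By the residue theorem,
\[
\int_B\bar\xi\,d\mu_j
=\int_B\zeta^\sharp\,d\mu_j-\overline{\int_B\psi\,d\mu_j}
=\frac{\partial h_j(b)}{\psi'(b)}\,.
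\]
Thus $\partial h_1(b)$ and $\partial h_2(b)$ are both real multiples of
$\lambda$, contrary to the choice of $b$ in Lemma~\ref{lem:b}.
\end{proof}

\section{Taylor Coefficients}

Since $\psi$ is a local coordinate at $b$, every $f\in\HH(X)$ has an
expansion
\[
f=f(b)+c_1(f)\,\psi+c_2(f)\,\psi^2+\cdots
\]
near $b$. If $f=\psi u$ with $u\in\MM$, then $u(b)=c_1(f)$. By
Lemma~\ref{lem:zeta}, the function $(u-u(b))\zeta^\sharp$ lies in $\MM$ and
takes the value $c_2(f)$ at $b$. As
$\int_B\bar\zeta\,d\nu=\overline{\zeta(b)}=0$, equation \eqref{eq:mean}
gives
\begin{equation}\label{eq:coeffs}
c_1(\psi u)=\int_B u\,d\nu\,,\qquad
c_2(\psi u)=\int_B u\,\bar\zeta\,d\nu\,.
\end{equation}

\subsection{Scalar Functions}

We write $C=2+\max_B|\xi|$.

\begin{prop}\label{pro:scalar}
If $0<\epsilon<1/(2C)$, $f\in\HH_b$ and $\|f\|_\infty\le1$, then
\[
|c_1(f)|^2+2\epsilon|c_2(f)|\le1+\frac{k^2\epsilon^2}{1-2C\epsilon}\,.
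\]
\end{prop}

\begin{proof}
Write $f=\psi u$ with $u\in\MM$, so that $|u|\le1$ on $B$, and put
$c_j=c_j(f)$. After multiplying $f$ by a unimodular constant, we have
$0\le c_1\le1$ by \eqref{eq:coeffs}. Let $t=(1-c_1^2)^{1/2}$, and write
$u=1-\alpha+i\beta$ on $B$, with $\alpha\ge0$ and $\beta$ real. Then
$\int_B(1-\alpha)\,d\nu=c_1$, so
\[
\int_B\alpha\,d\nu=1-c_1\le t^2\,,\qquad
\int_B\beta^2\,d\nu\le1-\int_B(1-\alpha)^2\,d\nu\le t^2\,.
\]
Applying \eqref{eq:mean} to $(1-u)\psi$ and conjugating gives
$\int_B(\alpha+i\beta)\bar\psi\,d\nu=0$. Since
$\bar\zeta=\bar\xi+\bar\psi$ has integral zero, it follows that
\[
c_2=\int_B(-\alpha+i\beta)(\bar\xi+\bar\psi)\,d\nu
=i\int_B\beta\,\bar\xi\,d\nu-\int_B\alpha\,(\bar\xi+2\bar\psi)\,d\nu\,.
\]
The last integral has modulus at most $Ct^2$. Because $\beta$ is real, there
is a unimodular $\lambda$ with
\[
\left|\int_B\beta\,\bar\xi\,d\nu\right|
=\int_B\beta\,\Re(\lambda\xi)\,d\nu\le kt\,,
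\]
by the Cauchy--Schwarz inequality. Hence $|c_2|\le kt+Ct^2$, and
\[
c_1^2+2\epsilon|c_2|\le1+2k\epsilon t-(1-2C\epsilon)t^2
\le1+\frac{k^2\epsilon^2}{1-2C\epsilon}\,.\qedhere
\]
\end{proof}

\subsection{Matrix Functions}

With $2\times2$ matrices, we can achieve $K$ in place of $k$.

\begin{prop}\label{pro:matrix}
For each small $\epsilon>0$ there is an $F=(F_{jl})\in M_2(\HH_b)$ with
$\|F\|_\infty=1$ and $F_{11}=F_{22}$, such that, as $\epsilon\to0$,
\[
|c_1(F_{11})|^2+2\epsilon|c_2(F_{12})|=1+K^2\epsilon^2+O(\epsilon^3)\,.
\]
\end{prop}

\begin{proof}
Let
\[
G=\psi\left(I+\epsilon Z-\epsilon^2\eta I\right)\,,\qquad
Z=\begin{pmatrix}0&\xi\\-\xi^\sharp&0\end{pmatrix}.
\]
The entries of $G$ lie in $\psi\MM=\HH_b$. By \eqref{eq:onB}, we have
$Z^*=-Z$ and $Z^*Z=|\xi|^2I=(2\Re\eta)I$ on $B$. So
$G^*G=I+O(\epsilon^3)$ uniformly on $B$, and
$\|G\|_\infty=1+O(\epsilon^3)$ by the maximum principle.

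From \eqref{eq:mean} and \eqref{eq:onB} we get $2\Re\eta(b)=K^2$, so
\[
|c_1(G_{11})|^2=|1-\epsilon^2\eta(b)|^2=1-K^2\epsilon^2+O(\epsilon^4)\,.
\]
They also give $\int_B\bar\xi\psi\,d\nu=\xi^\sharp(b)\psi(b)=0$, so by
\eqref{eq:coeffs},
\[
c_2(G_{12})=\epsilon\int_B\xi\,(\bar\xi+\bar\psi)\,d\nu=K^2\epsilon\,.
\]
Now take $F=G/\|G\|_\infty$.
\end{proof}

\section{Representations}

Using nilpotent matrices to turn coefficient inequalities into
representations is in the spirit of Parrott's example \cite{Parrott}. On
planar domains, Misra \cite{Misra} used the measure $\nu$, and the M\"obius
reduction below, to treat $2\times2$ Jordan blocks, for which rational
dilation holds. Bhattacharyya and Misra \cite{BM} proposed seeking
counterexamples through an associated operator space.

Fix $r>0$ and $0<\epsilon<1/2$. Let $e_1,\ldots,e_4$ be the standard basis
of $\CC^4$, put $v=2\epsilon e_1+(1-4\epsilon^2)^{1/2}e_4$, and define a
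matrix $W$ by
\[
We_1=re_3\,,\qquad We_2=rv\,,\qquad We_3=We_4=0\,.
\]
Then $W^2e_2=2\epsilon r^2e_3$, while $W^2$ annihilates the other basis
vectors. In particular $W^3=0$, so
\begin{equation}\label{eq:pi}
\pi(f)=f(b)I+c_1(f)W+c_2(f)W^2
\end{equation}
defines a unital homomorphism $\pi:\HH(X)\to M_4(\CC)$. Let $T$ be the image
of the coordinate function $z$. Then $T-bI$ is nilpotent, so
$\sigma(T)=\{b\}$, and $\pi(p/q)=p(T)q(T)^{-1}$ on $\mathcal{R}(X)$.

\begin{prop}\label{pro:rep}
The homomorphism \eqref{eq:pi} has the following properties:
\begin{enumerate}
\item\label{itm:one} if $|c_1(f)|^2+2\epsilon|c_2(f)|\le r^{-2}$ for all
$f\in\HH_b$ with $\|f\|_\infty\le1$, then $\pi$ is contractive on $\HH(X)$;
\item\label{itm:two} if $F\in M_2(\HH_b)$, $F_{11}=F_{22}$ and
$|c_1(F_{11})|^2+2\epsilon|c_2(F_{12})|>r^{-2}$, then $\|\pi(F)\|>1$.
\end{enumerate}
\end{prop}

\begin{proof}
The matrices $U=(e_1\;\,e_2)$ and $V=(e_3\;\,v)$ are isometries from $\CC^2$
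to $\CC^4$, and for $f\in\HH_b$ we have
\[
\pi(f)=VA(f)U^*\,,\qquad
A(f)=\begin{pmatrix}rc_1(f)&2\epsilon r^2c_2(f)\\0&rc_1(f)\end{pmatrix}.
\]
A matrix $\left(\begin{smallmatrix}x&y\\0&x\end{smallmatrix}\right)$ has
norm $\frac12\bigl(|y|+\sqrt{|y|^2+4|x|^2}\,\bigr)$, so it is a contraction
if and only if $|x|^2+|y|\le1$.

The hypothesis of (\ref{itm:one}) therefore says that $\pi$ is contractive
on $\HH_b$. Given $f\in\HH(X)$ with $\|f\|_\infty<1$, put $w=f(b)$ and
$g=(f-w)/(1-\bar wf)$. Then $g\in\HH_b$ and $\|g\|_\infty<1$, so $\pi(g)$ is
a contraction. By von Neumann's inequality, so is
$\pi(f)=(\pi(g)+wI)(I+\bar w\pi(g))^{-1}$.

For (\ref{itm:two}), note that $\pi(F)$ has the same norm as the $4\times4$
matrix $\bigl(A(F_{jl})\bigr)_{j,l=1}^2$. Deleting the two middle rows and
the two middle columns of the latter leaves
\[
\begin{pmatrix}rc_1(F_{11})&2\epsilon r^2c_2(F_{12})\\
0&rc_1(F_{22})\end{pmatrix},
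\]
which by the same criterion is not a contraction.
\end{proof}

\section{The Counterexample}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $0<\epsilon<1/(2C)$, define $r>0$ by
\[
r^{-2}=1+\frac{k^2\epsilon^2}{1-2C\epsilon}=1+k^2\epsilon^2+O(\epsilon^3)\,.
\]
By Lemma~\ref{lem:gap}, $k<K$, so we can fix $\epsilon$ so small that the
function $F$ of Proposition~\ref{pro:matrix} satisfies
\[
|c_1(F_{11})|^2+2\epsilon|c_2(F_{12})|>r^{-2}\,.
\]
Let $\pi$ and $T$ be given by \eqref{eq:pi}, with this $r$ and $\epsilon$.
Propositions \ref{pro:scalar} and \ref{pro:rep}(\ref{itm:one}) show that
$\pi$ is contractive on $\HH(X)$, and hence on $\mathcal{R}(X)$.
Proposition~\ref{pro:rep}(\ref{itm:two}) shows that
$\|\pi(F)\|>1=\|F\|_\infty$.

By Runge's theorem, $F$ is the uniform limit on $X$ of a sequence
$F^{(m)}\in M_2(\mathcal{R}(X))$. Since $\pi$ is contractive,
$\pi(F^{(m)})\to\pi(F)$ entry by entry, so
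$\|\pi(F^{(m)})\|>\|F^{(m)}\|_\infty$ for large $m$. Thus $\pi$ is not
$2$-contractive on $\mathcal{R}(X)$.
\end{proof}

\end{document}
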